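\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\d{\delta}
\def\l{\lambda}
\def\o{\omega}

\title{\sc Symbolic dynamics for the planar $N$-body problem with arbitrary masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

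\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the planar Newtonian $N$-body problem, with $N\ge4$ and arbitrary positive masses. For every negative energy $h$ and every angular momentum $J$ such that $|h|J^2$ is large, we construct a compact collision-free invariant set on which a first return map has a full shift as a factor. Every periodic sequence of symbols is realized by a relative periodic solution. In particular the flow has positive topological entropy, and the number of relative periodic solutions grows at least exponentially with the period. No mass is assumed to be small and no symmetry is imposed. The solutions are obtained by gluing minimizing arcs. The main difficulty is to keep the degrees of freedom which do not take part in the coding bounded for all time. We overcome it by finding a region of the phase space in which the energy is a concave function of the actions.
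\end{abstract}

\section{Introduction and main results}\label{sec:intro}

The planar $N$-body problem describes the motion of $N$ point masses $m_1,\dots,m_N>0$ under their mutual attraction:
\begin{equation}\label{eq:newton}
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad q_i\in\R^2 .
\end{equation}
We fix the centre of mass at the origin. We denote by $\mathcal U_{h,J}$ the set of collision-free states with energy $h$ and angular momentum $J$, modulo rotations. Periodic orbits in $\mathcal U_{h,J}$ correspond to \emph{relative periodic solutions} of \eqref{eq:newton}, that is, solutions which are periodic in a uniformly rotating frame. Up to scalings and reflections, the flow on $\mathcal U_{h,J}$ with $h<0$ depends only on $|h|J^2$. In this paper we prove that this flow has a symbolic dynamics made of bounded collision-free solutions, for every $N\ge4$ and every choice of the masses, as soon as $|h|J^2$ is large.

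\paragraph{Motivations.} Soave and Terracini \cite{SoTe} constructed a symbolic dynamics for the $N$-centre problem at small negative energies, by a broken geodesics method. Soave \cite{So} extended it to slowly rotating centres. He proposed this model as a first step towards the problem in which all the bodies obey Newton's law.

Much is known about restricted problems, where one body is massless and the motion of the others is prescribed; see \cite{Mos,GMS,AGPY,KeMJ,GaMa} and the references therein. For the full three-body problem, after the work of Alekseev \cite{Al}, Moeckel \cite{Moe1,Moe2} obtained a symbolic dynamics for an open set of masses. Guardia, Mart\'in, Paradela and Seara \cite{GMPS} constructed hyperbolic sets whenever the three masses are not all equal. They point out that results for $N\ge4$ are very scarce. Clarke, F\'ejoz and Guardia \cite{CFG} proved Arnold diffusion in the spatial four-body problem. We know of no earlier construction of a compact invariant set of positive entropy for $N\geq4$ bodies with arbitrary given masses.

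One might try to add distant bodies to a chaotic triple. However, each new body exchanges energy and angular momentum with the others, and these small exchanges may accumulate over an infinite time. Our construction prevents this by minimization.

\subsection{Periodic solutions}

Let $x_j$ be the vector joining the centre of mass of $q_1,\dots,q_j$ to $q_{j+1}$. In our solutions the first $N-2$ bodies form a small \emph{core}. The vector $x_{N-2}$ (the \emph{planet}) describes a large ellipse, whose axis turns slowly because the core is not a point. The vector $x_{N-1}$ (the \emph{comet}) describes a much larger and very eccentric ellipse. These names do not refer to the size of the masses.

We denote by $\varpi(t)\in\R$ a continuous determination of the angle from the pericentre of the osculating ellipse of the comet to that of the planet, oriented according to the sign of $J$. The symbols count the turns made by $\varpi$ between two passages of the comet.

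\begin{theorem}\label{thm:main}
Let $N\ge4$, $m_1,\dots,m_N>0$, and let $S\ge2$ be an integer. There exists $\bar K>0$ such that, if $h<0$ and $|h|J^2\ge\bar K$, there are $n_0\in\N$ and $0<d_-<d_+$ with the following property. For every $m\geq1$ and every $m$-periodic sequence $(s_k)\in\{1,\dots,S\}^{\Z}$ there is a relative periodic solution of \eqref{eq:newton}, with energy $h$ and angular momentum $J$, such that
\begin{itemize}
\item $d_-\le|q_i(t)-q_j(t)|\le d_+$ for all $i\ne j$ and $t\in\R$;
\item the local minima of $|x_{N-1}|$ occur at an increasing sequence of times $(t_k)_{k\in\Z}$, and $t_m-t_0$ is a relative period;
\item $|\varpi(t_k)-\frac\pi2-2\pi b_k|<\frac1{10}$, where the integers $b_k$ satisfy $b_{k+1}-b_k=n_0+s_k$.
\end{itemize}
\end{theorem}

Note that $d_\pm$ depend neither on the sequence nor on its period.

\subsection{Symbolic dynamics}

The uniformity of the construction gives the following consequence.

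\begin{corollary}\label{cor:main}
Under the assumptions of Theorem \ref{thm:main}, there exist a compact set $\Pi\subset\mathcal U_{h,J}$, contained in a section of the flow and invariant under its first return map $\mathfrak R$, and a continuous surjective map $\mathfrak p:\Pi\to\{1,\dots,S\}^{\Z}$ such that
\[
\mathfrak p\circ\mathfrak R=\mathrm{shift}\circ\mathfrak p .
\]
The orbits through $\Pi$ form a compact collision-free set on which the flow has positive topological entropy. The number of periodic orbits of period at most $t$ in this set is at least $e^{ct}$, for some $c>0$ and all large $t$.
\end{corollary}

Since planar motions form an invariant subsystem, the spatial $N$-body problem also has a compact invariant set of positive entropy, for all masses.

\begin{remark}
As in \cite{SoTe,So,Moe2}, symbolic dynamics means here a semi-conjugacy. We do not claim that $\mathfrak p$ is injective or that $\Pi$ is hyperbolic. The method says nothing about small values of $|h|J^2$.
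\end{remark}

\subsection{Plan of the paper}

Section \ref{sec:prel} collects the perturbative tools. In Section \ref{sec:inner} we construct approximate action-angle variables for the first $N-1$ bodies in which the energy is strictly concave. This is done by induction on the number of bodies. The first step is the delicate one, because the averaged energy of a hierarchical triple is \emph{convex} in the angular momentum of its inner binary. We change this sign by placing the triple in a secular libration island, where the inner ellipse is very eccentric but not degenerate. The proof is postponed to Section \ref{sec:three}.

In Section \ref{sec:outer} we add the comet. On average it sees a slowly rotating distribution of mass, as in \cite{So}, which now reacts to it. Taking the mean anomaly of the comet as time, we obtain a convex time-periodic Hamiltonian. In Section \ref{sec:red} we minimize its action under constraints on one angle only. Minimality in the other angles confines all the actions, and the torque exerted at each passage shows that the constraints are inactive. The proofs of the main results are completed in Section \ref{sec:end}. All the effects we use are of polynomial size, so no exponentially small splitting has to be computed.

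\begin{remark}
Several ingredients are classical. Coding by the number of turns during a long excursion goes back to Sitnikov, Alekseev and Moser \cite{Al,Mos}. The resulting dynamics resembles Petrosky's Kepler map \cite{Pe} near the anti-integrable limit of Aubry and Abramovici \cite{AA}. The confinement of minimizers of convex nearly integrable systems is an idea of Bernstein and Katok \cite{BK}. For secular dynamics and invariant tori of planar triples, including nearly degenerate inner ellipses, see F\'ejoz \cite{Fe1,Fe2}. Second order quadrupolar terms, which we need when $m_1=m_2$, have been studied in astronomy; see \cite{Wi}.
\end{remark}

\section{Preliminaries}\label{sec:prel}

The masses are fixed and $R$ is a large parameter. The letters $c,C$ denote positive constants independent of $R$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. The symbol $o(\cdot)$ refers to $R\to\infty$ and is uniform in all the other variables. We set $\T=\R/2\pi\Z$ and $\{F,F'\}=\pa_\theta F\cdot\pa_AF'-\pa_AF\cdot\pa_\theta F'$.

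Let $M_j=m_1+\dots+m_j$, $\mu_j=M_jm_{j+1}/M_{j+1}$, $\kappa_j=M_jm_{j+1}$ and $y_j=\mu_j\dot x_j$. The Hamiltonian $H_n$ of the first $n$ bodies satisfies
\begin{equation}\label{eq:jacobi}
H_{n+1}=H_n+\frac{|y_n|^2}{2\mu_n}-\frac{\kappa_n}{|x_n|}+V_n(x_1,\dots,x_n).
\end{equation}
If $|x_j|\le\varrho$ for $j<n$ and $\varrho\le c|x_n|$, the Legendre expansion gives
\begin{equation}\label{eq:multipole}
V_n=-m_{n+1}\sum_{j<n}\mu_j\,Q(x_j,x_n)+O\Big(\frac{\varrho^3}{|x_n|^4}\Big),\qquad
Q(x,z)=\frac{|x|^2}{|z|^3}\,\frac{1+3\cos2\angle(x,z)}4 .
\end{equation}
The same estimate holds for the holomorphic extensions to complex $x_j$ with $|x_j|\le\varrho$ and complex $x_n$ within relative distance $1/10$ of a real vector. It can therefore be differentiated by Cauchy's inequalities.

For a Kepler Hamiltonian $|y|^2/2\mu-\kappa/|x|$ we use the Delaunay variables $(L,G,\ell,g)$, with $0<G<L$. The energy is $-\mu\kappa^2/2L^2$, the semi-major axis is $a=L^2/\mu\kappa$, and the eccentricity is $e=\sqrt{1-\eta^2}$, where $\eta=G/L$. The position $x$ is obtained by rotating through the angle $g$ the vector
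\[
a(\cos u-e,\ \eta\sin u),\qquad \ell=u-e\sin u .
\]
If $z$ has polar angle $\alpha$, averaging over $\ell$ gives
\begin{equation}\label{eq:averages}
\av{|x|^{-3}}=\frac{(\mu\kappa)^3}{L^3G^3},\qquad
\av{Q(x,z)}=\frac{a^2}{8|z|^3}\big(5-3\eta^2+15e^2\cos2(\alpha-g)\big).
\end{equation}
We need to control these variables as $e\to1$.

\begin{lemma}\label{lem:delaunay}
There is $c>0$ with the following property. Let $(L,G,\ell,g)$ be real with $0<\eta\le 9/10$, and let $r=|x|$. Then the position extends holomorphically to
\[
|L'-L|<cL,\qquad |G'-G|<cG,\qquad|\ell'-\ell|<c(r/a)^{3/2},\qquad|g'-g|<c,
\]
and there it differs from $x$ by at most $r/10$.
\end{lemma}

\begin{proof}
Take $|u|\le\pi$ and put $s=\sqrt{r/a}\asymp\eta+|u|$. Writing $u'=s\xi$ and $\eta'=s\zeta$, Kepler's equation becomes
\[
s^{-3}\ell'=s^{-3}\big(s\xi-\sqrt{1-s^2\zeta^2}\,\sin s\xi\big).
\]
The points $(\xi,\zeta,s)=(u/s,\eta/s,s)$ form a bounded set. Near its closure, which includes points with $s=0$, both the right-hand side and $s^{-2}(\cos u'-e',\eta'\sin u')$ are holomorphic. On that closure the $\xi$-derivative of the right-hand side equals $s^{-2}(1-e\cos u)=1$. The implicit function theorem therefore applies uniformly.
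\end{proof}

The next statement is the usual averaging procedure, stopped after finitely many steps.

\begin{lemma}\label{lem:averaging}
Let $H=H'(A')+H''(A)+F(A,\theta)$ be real-analytic on the complex domain $|A_i-A_i^0|<\mathsf r_i$, $|\mathrm{Im}\,\theta_i|<\mathsf s_i$, with $|F|\le\eps$. Here $(A',\theta')$ is a group of conjugate variables, and $\av\cdot$ is the average over $\theta'$. Assume that either
\begin{itemize}
\item $\theta'$ is a single angle and $|\pa H'/\pa A'|\ge\nu$; or
\item $H'=\o\cdot A'$, the Diophantine vector $\o$ and the widths $\mathsf s_i$ are fixed, and $\nu=1$.
\end{itemize}
Set
\[
\varkappa=\frac1\nu\Big(\frac{\eps}{\min_i\mathsf r_i\mathsf s_i}+\max_{i:\ \pa_{\theta_i}F\not\equiv0}\frac{\sup|\pa_{A_i}H''|}{\mathsf s_i}\Big).
\]
For every $k\geq2$, if $\varkappa$ is small, there is a real-analytic symplectic embedding $\Phi$ of the domain with halved widths such that
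\[
H\circ\Phi=H'+H''+Z+O(\eps\varkappa^k),\qquad
Z=\av F+\tfrac12\av{\{F,\chi\}}+O(\eps\varkappa^2)=\av F+O(\eps\varkappa).
\]
Here $Z$ does not depend on $\theta'$, and $\chi$ is defined by $\{\chi,H'\}=F-\av F$, $\av\chi=0$. The map $\Phi$ moves $A_i$ by $O(\eps/\nu\mathsf s_i)$ and $\theta_i$ by $O(\eps/\nu\mathsf r_i)$. It commutes with the translations of the angles which preserve $F$. A change of $F$ of size $\eps'\le\eps$, depending on the same angles, changes $Z$ by $O(\eps')$.
\end{lemma}

\begin{proof}
On a slightly smaller domain $\chi=O(\eps/\nu)$. The time-one map of $\chi$ transforms $H$ into
\[
H'+H''+\av F+\{H'',\chi\}+\tfrac12\{F+\av F,\chi\}+O(\eps\varkappa^2).
\]
The two brackets are $O(\eps\varkappa)$ by Cauchy's inequalities, and $\{H'',\chi\}$ and $\{\av F,\chi\}$ have zero average. We repeat this step $k$ times, gaining each time a factor $\varkappa$ in the part which depends on $\theta'$. The construction is holomorphic in $F$, so Cauchy's inequality also gives the last assertion.
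\end{proof}

Finally we recall Kolmogorov's theorem, with polynomial dependence on the data \cite{BGGS,Ch}.

\begin{theorem}\label{thm:kam}
For every $d$ there is $b>0$ such that the following holds for $0<\eps<1/2$. Let $E(A)$ and $f(A,\theta)$ be real-analytic on the complex $\eps$-neighbourhood of $\{A_*\}\times\T^d$. Assume that $|E|\le1/\eps$, $|\nabla^2E(A_*)^{-1}|\le1/\eps$, $|f|\le\eps^b$, and that $\o=\nabla E(A_*)$ satisfies $|k\cdot\o|\ge\eps|k|^{-d}$ for $k\in\Z^d\setminus\{0\}$. Then there are real-analytic symplectic coordinates $(I,\varphi)$, defined near $\{0\}\times\T^d$, in which
\[
E+f=E_*+\o\cdot I+\tfrac12\mathcal Q(\varphi)I\cdot I+O(|I|^3),
\]
with $|E_*-E(A_*)|+|\mathcal Q-\nabla^2E(A_*)|\le\eps^{-b}\sup|f|$.
\end{theorem}

If $f$ does not depend on $\theta_d$, neither do the periodic parts of the generating functions in Kolmogorov's iteration. In that case the change of variables commutes with the translations of $\theta_d$, and $A_d=I_d+\mathrm{const}$.

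\section{Inner dynamics}\label{sec:inner}

Let $X(\ell,g)$ be the position on the Kepler ellipse with $a=1$ and $e=1/2$. The following proposition contains all that we need to know about the core and the planet.

\begin{proposition}\label{prop:inner}
Let $n\ge3$, $d=2n-2$ and $k\in\N$. For every large $R$ there are weights
\[
\l_1,\dots,\l_{d-2}\in\{1,R^{-3}\},\qquad\l_{d-1}=R^{-2},\qquad\l_d=R^{-4},
\]
a box $\cA=\{|A_i-A_i^0|<\rho_i\}\subset\R^d$ with $\rho_i=cR^{-5/2}\l_i^{-1/2}$, and a real-analytic symplectic embedding of $\cA\times\T^d$ in the collision-free phase space of $H_n$, with the following properties. We write $\ell=\theta_{d-1}$ and $g=\theta_d$.
\begin{itemize}
\item[(i)] The angular momentum is $A_d$, and rotations act by translating $g$.
\item[(ii)] $H_n=E(A)+f(A,\theta)$, where $f$ does not depend on $g$. Both functions are holomorphic on the complex $R^{-3}$-neighbourhood of $\cA\times\T^d$, where $|E|\lesssim1$ and $|f|\lesssim R^{-k}$. Moreover $E(A^0)\to E_*<0$.
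\item[(iii)] On $\cA$ we have $-\nabla^2E\asymp\mathrm{diag}(\l_i)$ as quadratic forms, and $\rho_l|\pa^3_{ijl}E|\lesssim\sqrt{\l_i\l_j}$. The vector $\o=\nabla E(A^0)$ satisfies
\[
|\o_i|\lesssim\l_i^{3/4},\qquad\o_{d-1}\asymp R^{-3/2},\qquad R^{7/2}\o_d\to\Omega_*>0 .
\]
\item[(iv)] The osculating argument of pericentre of $x_{n-1}$ is $g+o(1)$. Let $x'=(x_1,\dots,x_{n-2})$ and $Y=x_{n-1}-RX(\ell,g)$, and let $D$ stand for any of the operators $\rho_i\pa_{A_i}$. On $\cA\times\T^d$,
\begin{gather*}
|x'|+|Dx'|\lesssim1,\qquad|D^2x'|\lesssim R,\qquad|\pa_\theta x'|\lesssim R^{1/2},\\
|Y|+|DY|+|D^2Y|+|\pa_\theta Y|\lesssim1,\qquad|\pa_{\theta_i}Y|\lesssim R^{-1/2}\ \text{ if }\l_i=1 .
\end{gather*}
\end{itemize}
\end{proposition}

\begin{lemma}\label{lem:three}
Proposition \ref{prop:inner} holds for $n=3$.
\end{lemma}

This lemma is proved in Section \ref{sec:three}. Here we carry out the induction.

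\begin{proof}[Proof of Proposition \ref{prop:inner}]
Assume the statement for $n$ bodies and every $k$, and let $d=2n-2$.

\emph{Step 1: an invariant torus for $n$ bodies.} By (iii), the image under $\nabla E$ of the box with halved sides contains a ball of radius $R^{-7}$. By the usual measure estimate, this ball contains a vector $\bar\o$ with $|j\cdot\bar\o|\ge R^{-8}|j|^{-d}$ for all $j\in\Z^d\setminus\{0\}$. We apply Theorem \ref{thm:kam} with $\eps=R^{-8}$ and $k\ge8b+5$. For large $R$ we obtain a torus with $E_*<0$ and $\mathcal Q$ negative definite.

\emph{We fix this torus once and for all}, and from now on $R$ and $k$ denote new parameters. The Birkhoff normal form at the torus gives
\[
H_n=E_*+\bar\o\cdot I+E_2(I)+O(|I|^{k+3}),
\]
where $E_2=O(|I|^2)$ is a polynomial and $\nabla^2E_2(0)=\av{\mathcal Q}<0$. Rotations translate $\varphi_d$, and the angular momentum is $J_*+I_d$ with $J_*$ constant.

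\emph{Step 2: adding a body.} Let $(L,G,\ell,g)$ be the Delaunay variables of $x_n$, and let $L^0,G^0\asymp R^{1/2}$ correspond to $a=R$ and $e=1/2$. We work on the complex domain
\[
|I|<R^{-1},\qquad|L-L^0|,\ |G-G^0|<cR^{1/2},
\]
with strips of fixed width for the angles. There $V_n=O(R^{-3})$.

We first average \eqref{eq:jacobi} over $\varphi$, by Lemma \ref{lem:averaging} with $\varkappa=O(R^{-1})$. By rotation invariance the result does not depend on $g$. We then average over $\ell$, with $\nu\asymp R^{-3/2}$ and $\varkappa=O(R^{-1/2})$. The two transformations move $(R^{-1/2}L,R^{-1/2}G,\ell,g)$ by $O(R^{-2})$, hence $x_n$ by $O(R^{-1})$. By \eqref{eq:multipole} and \eqref{eq:averages} we obtain $H_{n+1}=E+O(R^{-k})$, with
\[
E(I,L,G)=E_*+\bar\o\cdot I+E_2(I)-\frac{\mu_n\kappa_n^2}{2L^2}-\frac{c_*}{L^3G^3}+O(R^{-7/2}).
\]
The constant $c_*$ is a positive multiple of the mean of $\sum_{j<n}\mu_j|x_j|^2$ over the torus.

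We give weight $1$ to the $I_i$, weight $R^{-2}$ to $L$ and weight $R^{-4}$ to $G$. Cauchy's inequalities show that, on a smaller domain of the same type,
\[
\pa_I^2E=\av{\mathcal Q}+o(1),\qquad
\pa_L^2E=-\frac{3\mu_n\kappa_n^2}{L^4}(1+o(1)),\qquad
\pa_G^2E=-\frac{12c_*}{L^3G^5}(1+o(1)).
\]
The remaining second derivatives are $o(\sqrt{\l_i\l_j})$. Also $\pa_GE=3c_*L^{-3}G^{-4}(1+o(1))$.

Finally we replace $G$ by the total angular momentum $G+J_*+I_d$, and $\varphi_d$ by $\varphi_d-g$. In the weighted norm, the linear part of this change of actions is $o(1)$-close to the identity. This gives (i)--(iii), the third derivatives being estimated by Cauchy's inequalities.

On the complex polydisc of radii $2\rho_i$, the relative variations of $L$ and $G$ are $O(R^{-1})$. Hence $x'$ and $Y$ are bounded there, and $Y$ is independent of the first $d$ angles up to $O(R^{-1})$. This gives (iv).
\end{proof}

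\section{Outer dynamics}\label{sec:outer}

We apply Proposition \ref{prop:inner} with $n=N-1$ and $k=20$, so that $d=2N-4$. We write $z=x_{N-1}$, $V=V_{N-1}$, $\mu=\mu_{N-1}$ and $\kappa=\kappa_{N-1}$. The Delaunay variables of the comet are $(\Lambda,\Gamma,\tau,\gamma)$, and its Keplerian energy is $E_c=-\mu\kappa^2/2\Lambda^2$.

\subsection{Choice of the parameters}

The torque exerted during one passage will be proportional to
\[
\cM(\beta)=\int_{-\pi}^\pi(1+\cos v)\cos\big(\beta\xi(v)-2v\big)\,dv,\qquad\xi(v)=\tan\frac v2+\frac13\tan^3\frac v2 .
\]

\begin{lemma}
We have $\cM(\beta)<0$ for small $\beta>0$.
\end{lemma}

\begin{proof}
Since $\cM(0)=0$,
\[
\cM(\beta)=\int_{-\pi}^\pi(1+\cos v)(\cos\beta\xi-1)\cos2v\,dv+\int_{-\pi}^\pi(1+\cos v)\sin\beta\xi\,\sin2v\,dv .
\]
The first integrand is nonpositive where $\cos2v\ge0$. Elsewhere $\xi$ is bounded, so the integrand is $O(\beta^2)$. By dominated convergence, the second integral divided by $\beta$ tends to
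\[
\int_{-\pi}^\pi(1+\cos v)\,\xi\sin2v\,dv=\frac23\int_{-\pi}^\pi(1-\cos v)^2\cos v\,dv=-\frac{4\pi}3 .\qedhere
\]
\end{proof}

We fix such a $\beta$. Given $h<0$ and $J$ with $|h|J^2$ large, we define $R$ by
\[
|h|J^2=|E_*|\,(\beta\mu\kappa^2/\Omega_*)^{2/3}R^{7/3}.
\]
After a reflection and a scaling, which preserve $|h|J^2$, we may assume that
\begin{equation}\label{eq:param}
h=E(A^0)-\frac\kappa{2R^4},\qquad\frac{\o_dJ^3}{\mu\kappa^2}=\beta+o(1).
\end{equation}
We reduce by rotations: we set $\Gamma=J-A_d$, write $g$ for $g-\gamma$, and put $\gamma=0$.

The \emph{reference ellipse} of the comet has semi-major axis $R^4$ and angular momentum $\Gamma_0=J-A_d^0\asymp R^{7/6}$. We denote by $\Lambda_0$ its action, by $\nu$ its mean motion, and by $T=2\pi/\nu\asymp R^6$ its period. In this section and the next, \emph{$t$ denotes the new time $\tau/\nu$}. If $z_0(t)$ is the position on the reference ellipse, then
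\begin{equation}\label{eq:r}
r(t):=|z_0(t)|\asymp\big(R^{7/2}+\mathrm{dist}(t,T\Z)\big)^{2/3},\qquad\int_0^Tr^{-3}\,dt\lesssim R^{-7/2}.
\end{equation}
The main part of the interaction is
\[
V_0(\ell,g,t)=-m_N\mu_{N-2}\,Q\big(RX(\ell,g),z_0(t)\big)=O(R^2r^{-3})=O(R^{-5}).
\]
We denote by $\bar V_0(g,t)$ its average over $\ell$.

\subsection{A convex Hamiltonian}

We set $P=A^0-A$ and introduce the Euclidean norm
\[
\|P\|^2=-\nabla^2E(A^0)P\cdot P+\frac{3R^4}\kappa(\o\cdot P)^2\asymp\sum_i\l_iP_i^2+R^4(\o\cdot P)^2 .
\]
Let $(\cdot\,|\,\cdot)$ be its scalar product and $\|\cdot\|_*$ the dual norm. By Proposition \ref{prop:inner}(iii), the vectors $\be_i$ of the standard basis satisfy
\begin{equation}\label{eq:basis}
\|\be_i\|\lesssim R^2\l_i^{3/4},\qquad\|\be_i\|_*^2\lesssim\l_i^{-1},\qquad\|\be_d\|\asymp R^{-3/2}.
\end{equation}

\begin{proposition}\label{prop:outer}
There is $\sigma>0$ such that, for large $R$ and $\rho=\sigma R^{-5/2}$, there is a smooth Hamiltonian on $\R^d\times\T^d$, $T$-periodic in time, of the form
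\[
\cH(P,\theta,t)=\o\cdot P+\tfrac12\|P\|^2-V_0(\ell,g,t)+\cR(P,\theta,t),
\]
with the following properties. The set $\{\|P\|<\rho\}\times\T^d\times\R/T\Z$ embeds in $\mathcal U_{h,J}$. On this set the flow of $\cH$ is the reduced $N$-body flow, up to a change of time with derivative $1+o(1)$. Moreover $\cR=0$ for $\|P\|\ge2\rho$, and
\begin{itemize}
\item[(a)] $|\pa_P^2\cR\,w\cdot w|\le\frac14\|w\|^2$ for all $w$, and $\|\pa_P\cR(0,\theta,t)\|_*\lesssim R^4r^{-3}$;
\item[(b)] $|\pa_{\theta_i}\cR|\lesssim R^{3/2}r^{-3}$ for all $i$, and $|\pa_{\theta_i}\cR|\lesssim R^{1/2}r^{-3}$ if $\l_i=1$;
\item[(c)] $|\cR|\lesssim R^{-5}$ and $|\pa_t\cH|\lesssim R^2r^{-9/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\sigma_0>0$ such that $\|P\|\le\sigma_0R^{-5/2}$ implies $A\in\cA$. On this ball $|\o\cdot P|\lesssim R^{-9/2}$. We use the variables
\[
p=R^{5/2}P,\qquad\zeta=R^{9/2}\big(E_c+\kappa/2R^4\big),
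\]
with $\|p\|\le\sigma_0$ and $|\zeta|\le C$. We write $O_2(\cdot)$ for a bound which also holds for the first two derivatives in $(p,\zeta)$, those in $p$ being measured with $\|\cdot\|$.

Lemma \ref{lem:delaunay} gives $z-z_0=O_2(R^{-1/2}r)$. Since $r\gtrsim R^{7/3}$, formula \eqref{eq:multipole} with $\varrho\asymp R$ gives
\[
\pa_{x'}V=O(r^{-3}),\qquad \pa_{x_{N-2}}V=O(Rr^{-3}),
\]
and the second derivatives of $V$ in $(x',x_{N-2})$ are $O(r^{-3})$. The function $f$, with the derivatives we use, is $O(R^{-14})=O(r^{-3})$. Hence \eqref{eq:multipole} and Proposition \ref{prop:inner}(iv) yield
\begin{equation}\label{eq:V}
\begin{gathered}
V+f=V_0+O_2(R^{3/2}r^{-3}),\qquad\pa_\theta(V+f)=\pa_\theta V_0+O(R^{3/2}r^{-3}),\\
\pa_{\theta_i}(V+f)=O(R^{1/2}r^{-3})\quad\text{if }\l_i=1 .
\end{gathered}
\end{equation}
Lemma \ref{lem:delaunay} also gives $\pa_tV=O(R^2r^{-9/2})$.

The equation $H_N=h$ reads
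\[
E_c=E_c^0(P)-V-f,\qquad E_c^0(P):=h-E(A^0-P).
\]
Since $R^{9/2}(V+f)=O_2(R^{-1/2})$, it has a unique bounded solution $\zeta(p,\theta,t)$, whose first two derivatives in $p$ are bounded. Along the flow, $\tau$ increases at the rate $\pa_\Lambda H_N=\nu(1+O(R^{-1/2}))$. By isoenergetic reduction, $(A,\theta)$ evolves in the time $t$ with Hamiltonian $-\nu\Lambda$. Thus $(P,\theta)$ evolves with Hamiltonian $\cH^1=\nu(\Lambda(E_c)-\Lambda_0)$.

Let $\cH^0(P)=\nu(\Lambda(E_c^0(P))-\Lambda_0)$. At the reference energy we have $\nu\Lambda'=1$, $\nu\Lambda''=3R^4/\kappa$ and $\nu\Lambda'''\asymp R^8$. Therefore the second order Taylor polynomial of $\cH^0$ at $0$ is $\o\cdot P+\frac12\|P\|^2$. By Proposition \ref{prop:inner}(iii), the third derivatives of $\cH^0$ in $p$ are $O(R^{-5})$. Moreover
\[
\cH^1-\cH^0=-(V+f)\big(1+O_2(R^{-1/2})\big)=-V_0+O_2(R^{3/2}r^{-3}).
\]
Consequently the function $\cR^1=\cH^1-\o\cdot P-\frac12\|P\|^2+V_0$ satisfies the second bound in (a). For $\sigma\le\sigma_0/2$ and $\|P\|\le2\rho$ it also satisfies
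\[
|\cR^1|+\rho\|\pa_P\cR^1\|_*+\rho^2\|\pa_P^2\cR^1\|\le(C\sigma+o(1))\rho^2,
\]
with $C$ independent of $\sigma$. Implicit differentiation gives
\[
\pa_{(\theta,t)}\cH^1=-\big(1+O(R^{-1/2})\big)\,\pa_{(\theta,t)}(V+f),
\]
so (b) and (c) hold for $\cR^1$ and $\cH^1$.

We now define $\cR=\phi(\|P\|/\rho)\cR^1$, where $\phi$ is a fixed cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The first bound in (a) holds once $\sigma$ is fixed small enough.
\end{proof}

If $\l_i\ne1$ then $\|\be_i\|\lesssim R^{1/2}$, while $V_0$ does not depend on the angles with $\l_i=1$. Hence (b) gives, on the whole phase space,
\begin{equation}\label{eq:force}
\|\be_i\|\,|\pa_{\theta_i}\cH|\lesssim R^{5/2}r^{-3}\qquad(i=1,\dots,d).
\end{equation}
In particular the flow of $\cH$ is complete.

\subsection{One passage of the comet}

\begin{lemma}\label{lem:passage}
Let $(P,\theta)$ be a solution of $\cH$ with $\|P\|\le\rho$ on an interval $[t',t'']$ of length at most $T$. Then $\dot g=\o_d(1+o(1))$, and
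\[
\|P(t'')-P(t')\|=o(R^{-5/2}),\qquad
P_d(t'')-P_d(t')=\int_{t'}^{t''}\pa_g\bar V_0\,dt+o(R^{-3/2}).
\]
\end{lemma}

\begin{proof}
By (a), $|\dot\theta_i-\o_i|\lesssim\|\be_i\|R^{-5/2}$. In view of \eqref{eq:basis}, this gives $\dot\ell=\o_{d-1}(1+o(1))$ and $\dot g=\o_d(1+o(1))$.

We have $\dot P_i=\pa_{\theta_i}V_0-\pa_{\theta_i}\cR$. By (b) and \eqref{eq:r}, the integral of the second term is $O(R^{-3})$ if $\l_i=1$, and $O(R^{-2})$ otherwise.

For $i\in\{d-1,d\}$ write $\pa_{\theta_i}(V_0-\bar V_0)=\pa_\ell W$, with $W$ of zero mean in $\ell$. Then $W$ and $\pa_\theta W$ are $O(R^2r^{-3})$, and $\pa_tW=O(R^2r^{-9/2})$. Since $\dot g$ and $r^{-3/2}$ are $o(\o_{d-1})$, along the solution
\[
\pa_\ell W=\frac1{\o_{d-1}}\frac{dW}{dt}+o(R^2r^{-3}).
\]
The integral of this expression is $o(R^{-3/2})$. This proves the formula for $P_d$. It also shows that $P_{d-1}$ varies by $o(R^{-3/2})$ and $P_d$ by $O(R^{-3/2})$. Hence every $\l_i^{1/2}P_i$ varies by $o(R^{-5/2})$.

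Finally, by (c), $\cH$ varies by at most $CR^2\int_0^Tr^{-9/2}\,dt\lesssim R^{-5}$. Since $\cH=\o\cdot P+O(R^{-5})$ for $\|P\|\le\rho$, the quantity $R^2\,\o\cdot P$ varies by $O(R^{-3})$.
\end{proof}

\begin{lemma}\label{lem:torque}
There is $\eps_R>0$, with $\eps_R\asymp R^{-3/2}$, such that the following holds. If $g$ is continuous on $[-T/2,T/2]$ and $\dot g=\o_d(1+o(1))$ for $t\ne0$, then
\[
\int_{-T/2}^{T/2}\pa_g\bar V_0(g(t),t)\,dt=-\eps_R\big(\sin2g(0)+o(1)\big).
\]
\end{lemma}

\begin{proof}
Let $v$ be the true anomaly of $z_0$, and let $e_c=1+o(1)$ be its eccentricity. By \eqref{eq:averages},
\[
\pa_g\bar V_0=\tfrac{15}{16}m_N\mu_{N-2}R^2r^{-3}\sin2(g-v),\qquad
r^{-3}\,dt=\mu^2\kappa\,\Gamma_0^{-3}(1+e_c\cos v)\,dv .
\]
Also $dt=\Gamma_0^3(\mu\kappa^2)^{-1}(1+e_c\cos v)^{-2}\,dv$. By \eqref{eq:param}, it follows that $2(g(t)-g(0))\to\beta\xi(v)$, locally uniformly for $|v|<\pi$. By dominated convergence and parity, the integral equals
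\[
\tfrac{15}{16}m_N\mu_{N-2}\,\mu^2\kappa\,R^2\Gamma_0^{-3}\big(\cM(\beta)\sin2g(0)+o(1)\big).
\]
Since $\cM(\beta)<0$ and $R^2\Gamma_0^{-3}\asymp R^{-3/2}$, the lemma follows.
\end{proof}

\section{A finite-dimensional reduction}\label{sec:red}

Let $\cL(\theta,\dot\theta,t)$ be the Legendre transform of $\cH$. By (a), its Hessian in $\dot\theta$ lies between $\frac45\|\cdot\|_*^2$ and $\frac43\|\cdot\|_*^2$. Moreover $\pa_{\dot\theta}\cL=P$ and $\pa_\theta\cL=-\pa_\theta\cH$.

We lift only the angle $g$, so that curves take values in $\T^{d-1}\times\R$. Let $\mathfrak a(\theta,\theta')$ be the least action of a curve joining $\theta$ to $\theta'$ in the time interval $[0,T]$. By Tonelli's theorem (see \cite{Ma}), $\mathfrak a$ is continuous, and it is attained by solutions of the Euler--Lagrange equation.

Assume $R\ge S$ and put $n_0=\lfloor\o_dT/2\pi\rfloor$. Given an $m$-periodic sequence $(s_k)\in\{1,\dots,S\}^\Z$, let $b_0=0$, $b_{k+1}=b_k+n_0+s_k$, and
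\[
\cW_k=\T^{d-1}\times\Big[2\pi b_k+\frac\pi4,\ 2\pi b_k+\frac{3\pi}4\Big].
\]
On the compact set $\cW_0\times\dots\times\cW_{m-1}$ we consider the function
\[
\mathfrak F(\theta^0,\dots,\theta^{m-1})=\sum_{k=0}^{m-1}\mathfrak a(\theta^k,\theta^{k+1}),\qquad\theta^m:=\theta^0+2\pi b_m\be_d .
\]
We choose a minimizer of $\mathfrak F$, glue the corresponding minimizing arcs, and extend by periodicity. This gives a curve $\theta(t)$ with $\theta(kT)\in\cW_k$ and $\theta(t+mT)=\theta(t)+2\pi b_m\be_d$.

\begin{proposition}\label{prop:red}
If $R$ is large, independently of $m$ and $(s_k)$, this curve is a solution of the Euler--Lagrange equation on the whole of $\R$. Moreover
\[
\sup_t\|P(t)\|=o(R^{-5/2}),\qquad g(kT)=2\pi b_k+\frac\pi2+o(1).
\]
\end{proposition}

The key point is the following estimate. It concerns a single arc, so that errors do not accumulate along the sequence.

\begin{lemma}\label{lem:apriori}
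Let $\theta:[0,T]\to\T^{d-1}\times\R$ be a minimizing arc from a point of $\cW_k$ to a point of $\cW_{k+1}$, and let $P$ be its momentum. Then
\[
|P_d(T/2)|\lesssim R^{-7/4},\qquad\sup_{[0,T]}\|P\|=o(R^{-5/2}).
\]
\end{lemma}

\begin{proof}
Put $P^*=P(T/2)$. By \eqref{eq:force} and \eqref{eq:r},
\begin{equation}\label{eq:osc}
\sum_i\|\be_i\|\,|P_i(t)-P_i^*|\lesssim\frac{R^{5/2}}{R^{7/2}+\mathrm{dist}(t,T\Z)} .
\end{equation}
The right-hand side is $O(R^{-7/2})$ on $\mathcal I=[T/3,2T/3]$. Its mean over $[0,T]$ is $O(R^{-7/2}\log R)$.

\emph{Step 1: the free angles.} Let $i<d$. Let $\phi$ be the continuous function which is $0$ before $\mathcal I$, affine on $\mathcal I$, and $2\pi$ after $\mathcal I$. The curves $\theta\pm\phi\,\be_i$ coincide with $\theta$ outside $\mathcal I$ as curves in $\T^{d-1}\times\R$. By minimality,
\[
0\le\int_{\mathcal I}\Big(\pm\dot\phi\,P_i+\dot\phi^2\|\be_i\|_*^2+2\pi\sup_{P,\theta}|\pa_{\theta_i}\cH|\Big)\,dt .
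\]
We multiply by $\|\be_i\|$ and use \eqref{eq:basis}, \eqref{eq:force} and \eqref{eq:osc}. Since $r\asymp R^4$ on $\mathcal I$ and $\l_i\ge R^{-3}$, we obtain
\[
\|\be_i\|\,|P_i^*|\lesssim R^2\l_i^{-1/4}T^{-1}+R^{-7/2}\lesssim R^{-13/4}.
\]
Thus the vector $P^\circ=P^*-P_d^*\be_d$ satisfies $\|P^\circ\|\lesssim R^{-13/4}$.

\emph{Step 2: the constrained angle.} By the choice of $n_0$, we have $g(T)-g(0)=\o_dT+O(R)$. On the other hand
\[
\dot g-\o_d=(P\,|\,\be_d)+\pa_{P_d}\cR,\qquad
|\pa_{P_d}\cR|\le\|\be_d\|\big(\tfrac14\|P\|+CR^4r^{-3}\big).
\]
Taking means over $[0,T]$ and using \eqref{eq:r}, \eqref{eq:basis} and \eqref{eq:osc}, we find
\[
\frac{|(P^*|\,\be_d)|}{\|\be_d\|}\le\frac14\|P^*\|+CR^{-7/2}\log R .
\]
The component of $P^*$ orthogonal to $\be_d$ has norm at most $\|P^\circ\|$. Hence $\|P^*\|\lesssim R^{-13/4}$, and
\[
|P_d^*|\le\frac{\|P^*\|+\|P^\circ\|}{\|\be_d\|}\lesssim R^{-7/4}.
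\]

\emph{Step 3: the whole arc.} Consider the largest subinterval of $[0,T]$ containing $T/2$ on which $\|P\|\le\rho$. There Lemma \ref{lem:passage} gives $\|P\|=o(R^{-5/2})$, which is less than $\rho/2$. So this interval is $[0,T]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
The bound on $P$ follows from Lemma \ref{lem:apriori}. It remains to study the jump $\Delta=P(kT+)-P(kT-)$ at each junction.

A periodic variation of the curve which moves this junction with velocity $w$, and fixes the others, changes the action at the rate $-\Delta\cdot w$. Minimality therefore gives $\Delta_i=0$ for $i<d$. Writing $g_k=g(kT)-2\pi b_k$, it also gives
\[
\Delta_d\le0\ \text{ if }g_k=\tfrac\pi4,\qquad
\Delta_d\ge0\ \text{ if }g_k=\tfrac{3\pi}4,\qquad
\Delta_d=0\ \text{ otherwise}.
\]
We apply Lemma \ref{lem:passage} on both sides of $kT$, and then Lemma \ref{lem:torque}:
\[
P_d(kT+T/2)-P_d(kT-T/2)=\Delta_d-\eps_R\big(\sin2g_k+o(1)\big).
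\]
The left-hand side is $O(R^{-7/4})=o(\eps_R)$ by Lemma \ref{lem:apriori}. Hence
\[
\Delta_d=\eps_R\big(\sin2g_k+o(1)\big).
\]
This is positive at $g_k=\pi/4$ and negative at $g_k=3\pi/4$, so both cases are excluded. Thus $\Delta=0$ and $\sin2g_k=o(1)$, that is, $g_k=\pi/2+o(1)$.
\end{proof}

\section{Collision-free solutions and their coding}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The solution of Proposition \ref{prop:red} stays in $\{\|P\|\le\rho/2\}$. By Proposition \ref{prop:outer} it is a periodic orbit of the reduced $N$-body flow. It lies in a compact subset of $\mathcal U_{h,J}$ which does not depend on the sequence, and this gives $d_\pm$.

The radial velocity of $x_{N-1}$ has the sign of $\sin\tau$, and $\tau$ is increasing. Hence the local minima of $|x_{N-1}|$ are exactly the instants at which $\tau\in2\pi\Z$, that is, at which the new time belongs to $T\Z$. Finally $\varpi=g+o(1)$ by Proposition \ref{prop:inner}(iv).
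\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\Pi$ be the set of initial data, on the section $\tau=0$, of the solutions of $\cH$ such that
\begin{itemize}
\item $\|P(t)\|\le\rho/2$ for all $t\in\R$;
\item $g(kT)\in2\pi b_k+[\pi/4,3\pi/4]$ for all $k\in\Z$, for some integers $b_k$ with $s_k:=b_{k+1}-b_k-n_0\in\{1,\dots,S\}$.
\end{itemize}
These conditions are closed, so $\Pi$ is compact. It is invariant under the time-$T$ map of $\cH$, which is the first return map $\mathfrak R$.

Each $s_k$ is locally constant on $\Pi$. Hence $\mathfrak p=(s_k)_k$ is continuous, and it intertwines $\mathfrak R$ with the shift. Its image is compact and, by Proposition \ref{prop:red}, contains all the periodic sequences. So $\mathfrak p$ is surjective, and $\mathfrak R|_\Pi$ has entropy at least $\log S$.

In the normalization \eqref{eq:param} the physical return times are at most $2T$. By Abramov's formula and the variational principle, the flow has entropy at least $(\log S)/2T$. For the same reason there are at least $S^m/m$ distinct periodic orbits of period at most $2mT$.
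\end{proof}

\section{Proof of the three-body lemma}\label{sec:three}

We prove Lemma \ref{lem:three}. Put $\d=R^{-1/2}$, and let $(L_i,G_i,\ell_i,g_i)$ be the Delaunay variables of $x_i$, for $i=1,2$. In this section $(r,\alpha)$ are the polar coordinates of $x_2$, $e$ is its eccentricity, $\mu=\mu_2$ and $\kappa=\kappa_2$. We set
\[
G=G_1+G_2,\qquad\psi=g_1-g_2,\qquad G_*=\frac{5L_1^2}{2G}.
\]
The pairs $(G_1,\psi)$ and $(G,g_2)$ are canonical. The vector $\mathsf z=(L_1,\d L_2,\d G)$ varies in a small fixed complex ball. Its centre has $L_1=1$, and values of $(L_2,G)$ equal to the actions of an ellipse with $a=R$ and $e=1/2$. We let $G_1$ vary within $c\d$ of the central value of $G_*\asymp\d$.

On the real domain $|x_1|\gtrsim\d^2$, so there are no collisions. By Lemma \ref{lem:delaunay}, the function $V_2=O(\d^6)$ is holomorphic for $|\mathrm{Im}\,\ell_1|<c\d^3$, with strips of fixed width for the other angles.

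\subsection{Elimination of the mean anomalies}

We apply Lemma \ref{lem:averaging} to the angle $\ell_1$, with $F=V_2$, $\nu\asymp1$ and $\varkappa=O(\d^3)$. We call the transformation $\Phi_1$. In $\av{\{F,\chi\}}$, the pair $(L_1,\ell_1)$ contributes $-\pa_{L_1}\av{F\,\pa_{\ell_1}\chi}=O(\d^{12})$, after an integration by parts. The other pairs contribute $O(\d^{11})$. The averaged perturbation is therefore
\begin{equation}\label{eq:model}
-\frac{U_2}{r^3}-\frac{U_3}{r^4}-\frac{U_4}{r^5}+O(\d^{11}),\qquad
U_l=m_3\sigma_l\big\langle|x_1|^l\,\mathsf P_l(\cos\angle(x_1,x_2))\big\rangle_{\ell_1}.
\end{equation}
Here $\mathsf P_l$ is the Legendre polynomial and $\sigma_l=m_1(-m_2/M_2)^l+m_2(m_1/M_2)^l$. Thus $\sigma_2,\sigma_4>0$, while $\sigma_3=0$ if and only if $m_1=m_2$.

Each $U_l$ is a trigonometric polynomial in $\alpha-g_1$. It extends to an even holomorphic function of $G_1$ on a fixed disc $|G_1|<c$. At $G_1=0$ the inner ellipse is a segment, so $U_l$ is a positive multiple of $(-1)^l\sigma_l\mathsf P_l(\cos(\alpha-g_1))$. In particular the coefficient $w_4$ of $\cos2(\alpha-g_1)$ in $U_4$ is positive for small $G_1$. By \eqref{eq:averages},
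\[
U_2=w_0+w_2\cos2(\alpha-g_1),\quad
w_0=c_0L_1^4\Big(5-\frac{3G_1^2}{L_1^2}\Big),\quad
w_2=15c_0L_1^4\Big(1-\frac{G_1^2}{L_1^2}\Big),
\]
with $c_0>0$. We call \emph{model} the system obtained by dropping the remainder in \eqref{eq:model}.

Next we average over $\ell_2$, with $\nu\asymp\d^3$ and $\varkappa=O(\d^2)$, by a transformation $\Phi_2$. We obtain
\[
H_3\circ\Phi_1\circ\Phi_2=-\frac{\mu_1\kappa_1^2}{2L_1^2}-\frac{\mu\kappa^2}{2L_2^2}+Z(L_1,L_2,G,G_1,\psi)+O(R^{-k}).
\]
By the last assertion of Lemma \ref{lem:averaging}, $Z$ differs by $O(\d^{11})$ from the normal form $Z^{\rm mod}$ of the model. The latter is defined on the larger domain $|G_1|<c$, where $\varkappa=O(\d^3)$.

\subsection{The secular pendulum}

\begin{lemma}\label{lem:pendulum}
Let $j=1$ if $m_1\ne m_2$, and $j=2$ if $m_1=m_2$. Put $G_1=G_*+\d^jp$. On a fixed complex domain $|p|<c$, $|\mathrm{Im}\,\psi|<c$, we have
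\[
Z=Z_0(L_1,L_2,G)+\d^{6+2j}\big(\mathsf a(\mathsf z)p^2+\mathsf b(\mathsf z)\cos j\psi+O(\d)\big).
\]
Here $Z_0=-5c_0(\mu\kappa)^3L_1^4L_2^{-3}G^{-3}(1+O(\d^2))$, and $\mathsf a>0$, $\mathsf b\ne0$ for real $\mathsf z$.
\end{lemma}

\begin{proof}
Let $v=\alpha-g_2$ be the true anomaly of $x_2$. The measure $r^{-l-1}d\ell_2$ is proportional to $(1+e\cos v)^{l-1}dv$. So the term $w_2$ has zero average, and the average of $-U_2/r^3$ is
\[
-\frac{(\mu\kappa)^3w_0}{L_2^3(G-G_1)^3}
=-\frac{c_0(\mu\kappa)^3L_1^4}{L_2^3G^3}\Big(5+\frac{3G_*^2}{L_1^2}-\frac{3(G_1-G_*)^2}{L_1^2}+O(\d^4)\Big).
\]
This gives $Z_0$ and $\mathsf a$. For $j=2$, the term $O(\d^4)$ is independent of $p$ up to $O(\d^5)$, and we include it in $Z_0$.

If $m_1\ne m_2$, the average of $-U_3/r^4$ is $\d^8\mathsf b\cos\psi+O(\d^{10})$, where $\mathsf b$ is a nonzero multiple of $\sigma_3e$. All the other terms of $Z$ are $O(\d^9)$, and the lemma follows.

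Now let $m_1=m_2$, so that $U_3=0$. The average of $-U_4/r^5$ has order $\d^{10}$. The second order term of Lemma \ref{lem:averaging} has the form $\d^9Z_a+\d^{10}Z_b+O(\d^{11})$, where $Z_a$ and $Z_b$ are fixed holomorphic functions of $(L_1,G_1,\d L_2,\d G_2,\psi)$. The function $Z_a$ comes from the bracket in $(G_1,g_1)$, so it is odd in $G_1$. Since $G_1=G_*+O(\d^2)$, these contributions add up to
\[
\d^{10}\,\mathsf B(\psi,\mathsf z)+O(\d^{11}),
\]
with $\mathsf B$ holomorphic and independent of $\d$. It remains to identify $\pa_\psi\mathsf B$, and it is enough to do so for real values of the variables. We compute in two ways the drift of $G_1$ in the model during one outer revolution.

\emph{Step 1: the polar angle as time.} Let $E_0\asymp-\d^2$ be the energy of the model minus the constant $-\mu_1\kappa_1^2/2L_1^2$, and let $p_r$ be the radial momentum of $x_2$. Then
\[
G_2^2=\mathcal G^2+2\mu\Big(\frac{U_2}r+\frac{U_4}{r^3}\Big),\qquad
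\mathcal G^2:=2\mu r^2\Big(E_0+\frac\kappa r\Big)-r^2p_r^2 .
\]
With $\alpha$ as time, the Hamiltonian is $-G_2$. In this step $e$ and $v$ refer to the Kepler ellipse with energy $E_0$ and angular momentum $\mathcal G$, and $g_2:=\alpha-v$. They differ from the osculating quantities by $O(\d^4)$.

The flow of $-\mathcal G$ translates $v$ with unit speed. Hence $(\mathcal G,g_2)$ are canonical variables, in which the Hamiltonian is $K=\mathcal G-G_2$. Put $k_0=\mu^2\kappa$ and $\Theta=1+e\cos(\alpha-g_2)$. Since $1/r=\mu\kappa\Theta/\mathcal G^2$, we get
\[
K=-\frac{k_0\Theta U_2}{\mathcal G^3}+\frac{k_0^2}{\mathcal G^7}\Big(\frac12\Theta^2U_2^2-\kappa\Theta^3U_4\Big)+O(\d^{11}).
\]
Let $K_l$ be the coefficient of $\exp(il\alpha)$ in the first term. We apply Lemma \ref{lem:averaging} in the extended phase space. After a change of variables of size $O(\d^3)$, the Hamiltonian becomes
\[
\bar K=\av K_\alpha+\sum_{l=1}^3\frac il\{K_l,K_{-l}\}+O(\d^9).
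\]
Each of $K_2$ and $K_3$ is a single exponential in $(g_1,g_2)$, so their brackets do not depend on the angles. For $l=1$,
\[
K_1=a_1\exp(-ig_2)+a_2\exp\big(i(g_2-2g_1)\big),\qquad
a_1=-\frac{k_0ew_0}{2\mathcal G^3},\quad a_2=-\frac{k_0ew_2}{4\mathcal G^3}.
\]
The part of $i\{K_1,K_{-1}\}$ which depends on the angles is
\[
2\big(a_1\pa_{\mathcal G}a_2-a_2\pa_{\mathcal G}a_1+2a_2\pa_{G_1}a_1\big)\cos2\psi
=\frac{k_0^2e^2}{2\mathcal G^6}\,w_2\,\pa_{G_1}w_0\,\cos2\psi ,
\]
because $a_1/a_2$ does not depend on $\mathcal G$. The corresponding part of $\av K_\alpha$ is
\[
\frac{k_0^2e^2}{4\mathcal G^7}\,(w_0w_2-3\kappa w_4)\cos2\psi .
\]
For $G_1=G_*+O(\d^2)$ we have $\pa_{G_1}w_0=-3w_0/\mathcal G+O(\d^2)$. Therefore
\begin{equation}\label{eq:drift}
\pa_{g_1}\bar K=\frac{k_0^2e^2}{2\mathcal G^7}\,(5w_0w_2+3\kappa w_4)\sin2\psi+O(\d^8).
\end{equation}
Both terms in the parenthesis are positive, so no cancellation occurs.

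\emph{Step 2: comparison.} Take an orbit of the model with $G_1=G_*+O(\d^2)$. We follow it, in the variables of $Z^{\rm mod}$, while $\ell_2$ increases by $2\pi$. This takes a time $2\pi\nu_2^{-1}(1+O(\d^4))$, where $\nu_2=\mu\kappa^2/L_2^3\asymp\d^3$.

Along the orbit $\pa_{G_1}Z^{\rm mod}=O(\d^8)$ at fixed $G$, and $\pa_\psi Z^{\rm mod}=O(\d^{10})$. So $\psi$ changes by $O(\d^5)$, $\alpha$ changes by $2\pi+O(\d^3)$, and the normalized $G_1$ changes by
\[
-2\pi\nu_2^{-1}\d^{10}\pa_\psi\mathsf B+O(\d^8).
\]
In particular, modulo rotations and disregarding the cyclic angle $\ell_1$, the initial and final states are $O(\d^5)$-close.

The two normalized versions of $G_1$ differ by a rotation invariant function. This function is $O(\d^3)$, together with its first derivatives in $G_1$, $\d L_2$, $\d G_2$ and the angles. Hence the two increments agree up to $O(\d^8)$. The second one is $-2\pi\pa_{g_1}\bar K+O(\d^8)$. By \eqref{eq:drift}, $\pa_\psi\mathsf B$ is a positive multiple of $\sin2\psi$. We include the mean value of $\d^{10}\mathsf B$ in $Z_0$, and the proof is complete.
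\end{proof}

\subsection{Conclusion of the proof of Lemma \ref{lem:three}}

Fix a small libration curve of the pendulum $\mathsf ap^2+\mathsf b\cos j\psi$, contained in $|p|<c/2$. The period of libration has positive derivative with respect to the energy. Hence the energy, as a function of the action, has negative second derivative. This is where the sign of the twist is reversed.

The same holds, for small $\d$, for the one-degree-of-freedom Hamiltonian in parentheses in Lemma \ref{lem:pendulum}. Its action-angle variables near this curve are holomorphic on a fixed complex domain, also with respect to $\mathsf z$. Let $\Sigma$ be their generating function. We define a symplectic change $\Phi_3$ by the generating function
\[
L_1\ell_1+L_2\ell_2+Gg_2+G_*\psi+\d^j\,\Sigma(\psi,\d^{-j}I,\mathsf z).
\]
Since $\psi$ ranges in a small interval, the term $G_*\psi$ is well defined. The new actions are $A=(L_1,I,L_2,G)$. The new angles satisfy
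\[
\theta_1-\ell_1=O(\d),\qquad\theta_3-\ell_2=O(\d^2),\qquad\theta_4-g_2=O(\d^2).
\]
We use the embedding $\Phi_1\circ\Phi_2\circ\Phi_3$, with weights $(1,\d^6,\d^4,\d^8)$. The radii of the box are $c(\d^5,\d^2,\d^3,\d)$, so the complex polydisc with doubled radii lies in the domain of $\Phi_3$. The integrable part is
\[
E=-\frac{\mu_1\kappa_1^2}{2L_1^2}-\frac{\mu\kappa^2}{2L_2^2}+Z_0+\d^{6+2j}\,\mathcal E(\d^{-j}I,\mathsf z).
\]
Here $\mathcal E$ is bounded and holomorphic. For real arguments, its second derivative in the first variable is at most $-c$.

The diagonal entries of $-\nabla^2E$ are positive, of orders $1,\d^6,\d^4,\d^8$. The entries $\pa_I\pa_{L_2}E$ and $\pa_I\pa_GE$ are $O(\d^{7+j})$, the entry $\pa_{L_2}\pa_GE$ is $O(\d^8)$, and the mixed entries involving $L_1$ are $O(\d^7)$. All the mixed entries are thus $o(\sqrt{\l_i\l_l})$. The frequencies have orders $1,\d^{6+j},\d^3,\d^7$, and $\d^{-7}\pa_GE$ has a positive limit at the centre of the box. Together with Cauchy's inequalities, this proves (iii).

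Property (i) holds because all the transformations commute with rotations. The map $\Phi_2\circ\Phi_3$ sends the complex $\d^6$-neighbourhood of $\cA\times\T^4$ into $|\mathrm{Im}\,\ell_1|\lesssim\d^5$, hence into the domain of $\Phi_1$. This proves (ii).

For (iv) we use the scaled variables
\[
\mathsf u=(L_1,\ G_1/\d,\ \ell_1/\d,\ g_1),\qquad\mathsf v=(\d L_2,\ \d G_2,\ \ell_2,\ g_2).
\]
Let $\mathsf v_0=(\d A_3^0,\d A_4^0,\theta_3,\theta_4)$; it corresponds to the position $RX(\theta_3,\theta_4)$. The map $\Phi_2\circ\Phi_3$ commutes with the translations of the first angle. Under this map, by Cauchy's inequalities, the first and second derivatives of $\mathsf u$ with respect to $D$ and $\pa_{\theta_i}$, $i\ne1$, are $O(1)$. Likewise $\mathsf v-\mathsf v_0=O(\d^2)$, together with those derivatives.

The map $\Phi_1$ moves $\mathsf u$ by $O(\d^3)$ and $\mathsf v$ by $O(\d^7)$. Each derivative of these displacements in $(\mathsf u,\mathsf v)$ costs at most a factor $\d^{-2}$. For the full embedding we obtain
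\begin{gather*}
D\mathsf u=O(1),\qquad D^2\mathsf u=O(\d^{-1}),\qquad\pa_\theta\mathsf u=O(\d^{-1}),\qquad\pa_{\theta_1}\mathsf v=O(\d^4),\\
|\mathsf v-\mathsf v_0|+|D\mathsf v|+|D^2\mathsf v|+|\pa_\theta(\mathsf v-\mathsf v_0)|=O(\d^2).
\end{gather*}
By Lemma \ref{lem:delaunay} and the bound $|x_1|\gtrsim\d^2$, the first derivatives of $x_1$ in $\mathsf u$ are $O(1)$ and the second ones are $O(\d^{-2})$. Finally $x_2/R$ is a fixed analytic function of $\mathsf v$. The estimates in (iv) follow from the chain rule. \qed

\end{document}
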